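\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\lo}[1]{\mathcal{L}(#1)}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Bohr}{Bohr}
\DeclareMathOperator{\osc}{osc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Exponent $1/4$ for progressions and linear systems]{Exponent $1/4$ for three-term progressions and for systems of linear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that any $A\subseteq\{1,\ldots,N\}$ of size at least
\[\exp(-(\log N)^{1/4-o(1)})N\]
contains, for any fixed $k$, some $k$ distinct integers together with all of their midpoints. The case $k=2$ is that of three-term arithmetic progressions, where Raghavan obtained the exponent $1/6$. The same bound holds for a class of translation-invariant systems that includes all binary systems, and all systems of $r$ equations in at least $2r+1$ variables whose $r\times r$ minors are non-zero.
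\end{abstract}
\maketitle

Kelley and Meka \cite{KM} proved that a subset of $\{1,\ldots,N\}$ with no non-trivial three-term arithmetic progression has size at most $\exp(-c(\log N)^{1/12})N$. The exponent $1/12$ was raised to $1/9$ by Bloom and Sisask \cite{BS2} and then to $1/6-o(1)$ by Raghavan \cite{Ra}. Behrend's construction \cite{Be} shows that it cannot exceed $1/2$.

In this paper we obtain the exponent $1/4-o(1)$, and show that the same density forces much larger patterns. A \emph{$k$-configuration} is a set $\{(x_i+x_j)/2:1\le i\le j\le k\}$ with $x_1,\ldots,x_k$ distinct. Thus a $2$-configuration is a non-trivial three-term progression.

\begin{theorem}\label{th-main}
Let $k\ge2$. If $A\subseteq\{1,\ldots,N\}$ contains no $k$-configuration then
\[\abs A\ll_k\exp\left(-c(\log N)^{1/4}(\log\log N)^{-6}\right)N\]
for some $c=c(k)>0$. In particular this holds, with absolute constants, if $A$ has no non-trivial three-term arithmetic progression.
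\end{theorem}

For general $k$, Beker \cite{Bek} proved such a bound with exponent $1/16$, building on work of Filmus, Hatami, Hosseini, and Kelman \cite{FHHK}; see also \cite{Zh}. Quasipolynomial bounds for progressions of every length have been announced in \cite{OA}, and these give some positive exponent for each $k$. Our exponent does not deteriorate as the pattern grows.

Theorem~\ref{th-main} is a special case of a result about systems of equations. We identify a translation-invariant system with its solution space, a subspace $V\le\mathbb Q^m$ containing $\mathbf 1=(1,\ldots,1)$. We call $V$ \emph{layered} if there is a partition $\{1,\ldots,m\}=C_1\cup\cdots\cup C_t$ such that, for each $i$,
\begin{enumerate}
\item the coordinates indexed by $C_i$ are linearly independent on $V$, and
\item some $v_i\in V$ is non-zero at every coordinate in $C_i$ and zero at every coordinate in $C_{i+1}\cup\cdots\cup C_t$.
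\end{enumerate}

\begin{theorem}\label{th-sys}
Let $V$ be layered, with no two coordinates equal throughout $V$. If $A\subseteq\{1,\ldots,N\}$ and no point of $V\cap A^m$ has distinct coordinates then
\[\abs A\ll_V\exp\left(-c(\log N)^{1/4}(\log\log N)^{-6}\right)N\]
for some $c=c(V)>0$.
\end{theorem}

There are two main families of examples. The first is the binary systems, parametrised by the forms $x_i$ together with at most one form $ax_i+(1-a)x_j$, where $a\in\mathbb Q\setminus\{0,1\}$, for each pair $i<j$. Here $C_i$ consists of the forms whose first variable is $x_i$. This family includes $k$-configurations.

The second family is of the kind studied by Roth \cite{Ro}. Suppose that $V$ is the kernel of an $r\times m$ matrix with zero row sums, and that after deleting any one column there remain two disjoint non-singular $r\times r$ submatrices. Taking complements, for each $j$ we can write $\{1,\ldots,m\}=I\cup I'$, where $I$ and $I'$ both contain $j$ and both index independent coordinates. Some $v\in V$ is non-zero at $j$ and vanishes on $I\setminus\{j\}$, and so is supported in $I'$. We may therefore build the layers greedily, at each stage picking an unused $j$ and taking the unused part of the support of $v$.

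We deduce Theorem~\ref{th-sys} from a count of solutions. For a finite abelian group $G$ let $V_G\le G^m$ be generated by the vectors $(v_1x,\ldots,v_mx)$ with $v\in V\cap\Z^m$ and $x\in G$. Since $V\cap\Z^m$ is a direct summand of $\Z^m$, any basis of it identifies $V_G$ with $G^{\dim V}$.

\begin{theorem}\label{th-count}
For every layered $V$ there is an integer $M\ge1$ such that the following holds. Let $G$ be a finite abelian group of order coprime to $M$, let $A\subseteq G$ have density $\alpha>0$, and let $L=\log(3/\alpha)$. Then
\[\abs{V_G\cap A^m}\ge\exp\left(-O_V(L^4(\log L)^{24})\right)\abs{V_G}.\]
If $G=\mathbb F_p^n$ then the first factor can be replaced by $p^{-O_V(L^3(\log L)^{23})}$.
\end{theorem}

We do not reach Behrend's exponent $1/2$, and we make no claim about systems of complexity one that are not layered.

The main new ingredient, given in Section~\ref{sec-smooth}, replaces the almost-periodicity step of the Kelley-Meka argument. Sifting produces a measure $\nu$, bounded by about $\exp(L^2)$ times the uniform measure, whose convolution with $1_A$ is too large in $L^q$. We show that a function whose values vary by a factor of at most $e^\ell$ can be averaged over a Bohr set of rank about $L^2\ell$ without losing this property. If this averaging fails to halve $\ell$, then we have a density increment of size $e^{\Omega(\ell)}$, which pays for the rank. Otherwise we repeat with the averaged function. Each unit of logarithmic density therefore costs rank $L^{2+o(1)}$. Since this works for every fixed $q$, it can be combined with the graph counting method of \cite{FHHK}, as we do in Section~\ref{sec-count}.

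\subsection*{Notational conventions}
We write $\lo\alpha=\log(2/\alpha)$, and $G$ is always a finite abelian group. A \emph{measure} is a non-negative function with sum $1$. For a measure $\nu$ and a function $f$ we write
\[f\circ\nu(z)=\E_{y\sim\nu}f(z+y)\quad\text{and}\quad\tau_vf(z)=f(z+v).\]
For positive $f$ let $\osc f=\log(\max f/\min f)$. If we multiply a measure by $f$ and renormalise then it grows pointwise by a factor of at most $e^{\osc f}$.

For a non-negative function $K$ on a product of two probability spaces we use the grid norm of \cite{KLM},
\[\norm K_{U(q,p)}=\Big(\E_{u_1,\ldots,u_q}\E_{z_1,\ldots,z_p}\prod_{i\le q,\,j\le p}K(u_i,z_j)\Big)^{1/qp}.\]
By Jensen's inequality this is non-decreasing in both $q$ and $p$.

For $\Gamma\subseteq\widehat G$ of size $d\ge1$ let
\[\norm x_\Gamma=\max_{\gamma\in\Gamma}\abs{1-\gamma(x)}\quad\text{and}\quad\Bohr(\Gamma,\rho)=\{x:\norm x_\Gamma\le\rho\}.\]
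For $R\ge1$ let $\beta_{\Gamma,R}$ be the measure proportional to $\exp(-R\norm x_\Gamma)$. We call a measure $\beta$ \emph{$(\Gamma,R)$-smooth} if $\beta(x+v)\le e^{R\norm v_\Gamma}\beta(x)$ for all $x,v$. Every translate of $\beta_{\Gamma,R}$ has this property.

The pigeonhole principle gives $\abs{\Bohr(\Gamma,2\rho)}\le7^d\abs{\Bohr(\Gamma,\rho)}$ and $\abs{\Bohr(\Gamma,1/R)}\ge(8R)^{-d}\abs G$. Since $\sum_xe^{-R\norm x_\Gamma}=\int_0^\infty e^{-u}\abs{\Bohr(\Gamma,u/R)}\,du$, the mean of $e^{R\norm x_\Gamma/2}$ under $\beta_{\Gamma,R}$ is at most $7^d$. Hence
\begin{equation}\label{eq-bohr}
\P_{x\sim\beta_{\Gamma,R}}\big(R\norm x_\Gamma>4d+2u\big)\le e^{-u}\quad\text{and}\quad\max\beta_{\Gamma,R}\le e(8R)^d/\abs G.
\end{equation}

If $c$ is coprime to $\abs G$ then we write $\Gamma/c=\{x\mapsto\gamma(c^{-1}x):\gamma\in\Gamma\}$. We have $\norm x_\Gamma\le\abs c\norm x_{\Gamma/c}$, and if $x\sim\beta_{\Gamma,R}$ then $cx\sim\beta_{\Gamma/c,R}$.

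\section{A smoothing procedure}\label{sec-smooth}

The only result we quote is the local form of Chang's lemma due to Sanders. The statement below is \cite[Proposition 5.3]{SS}, with $\rho_0$ chosen so that the Bohr set is regular.

\begin{lemma}\label{lem-chang}
Let $\abs\Gamma=d\ge1$ and $\rho,\epsilon\in(0,1]$. There is $\rho_0\in[\rho/2,\rho]$ with the following property. If $T\subseteq\Bohr(\Gamma,\rho_0)$ has relative density $\tau>0$ then there are $\Lambda\subseteq\widehat G$ and $\rho'\le\rho$ with
\[\abs\Lambda\ll\lo\tau\quad\text{and}\quad\rho'\gg\frac{\rho\epsilon}{d^2\lo\tau}\]
such that $\abs{1-\gamma(v)}\le\epsilon$ whenever $\abs{\E_{t\in T}\gamma(t)}\ge1/2$ and $v\in\Bohr(\Gamma\cup\Lambda,\rho')$.
\end{lemma}

Throughout this section we fix an integer $q\ge2$, on which all constants may depend, and two $(\Gamma,R)$-smooth measures $\beta_0,\beta_1$, where $\abs\Gamma=d\ge1$. Inner products and $L^q$ norms are taken with respect to $\beta_0$. For positive $f$ and $s\ge0$ let
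\[F_f(s)=\max\{\log\norm{f\circ\nu}_q:\nu\text{ is a measure with }\nu\le e^s\beta_1\}.\]
This is non-decreasing, is right-continuous by compactness, and lies between $\log\min f$ and $\log\max f$. We also define
\[g(y_1,\ldots,y_q)=\E_{z\sim\beta_0}f(z+y_1)\cdots f(z+y_q),\]
so that $\norm{f\circ\nu}_q^q$ is the mean of $g$ under $\nu^{\otimes q}$.

We use the sifting argument of Kelley and Meka in the following form. Expanding the power gives
\begin{equation}\label{eq-sift}
g(y_1,\ldots,y_q)^k=\E_{z_1,\ldots,z_k\sim\beta_0}\psi_z(y_1)\cdots\psi_z(y_q),\quad\text{where }\psi_z=\prod_{i\le k}\tau_{z_i}f.
\end{equation}
The measure proportional to $g^k\nu^{\otimes q}$ is therefore a convex combination of measures $\nu'^{\otimes q}$ with $\nu'\le e^{k\osc f}\nu$. We will also use that for $a,b\ge0$
\begin{equation}\label{eq-amgm}
(a^{q/2}-b^{q/2})^2\le a^q+(q-1)b^q-qab^{q-1}\le(q-1)(a^{q/2}-b^{q/2})^2.
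\end{equation}
After expanding, both inequalities are cases of the weighted AM-GM inequality.

\subsection{A single smoothing step}

The point of the next result is that the number of new characters is essentially linear in both $S$ and $\ell$.

\begin{proposition}\label{prop-step}
There is a constant $C$ such that the following holds. Let $\delta\in(0,1/2)$ and suppose that
\[1\le\ell\le e^{1/\delta},\qquad S\ge C\delta^{-5}\ell^2,\qquad0\le s_0\le S/\delta.\]
If $f$ is positive and $\osc f\le\ell$ then there is $\Lambda\subseteq\widehat G$ with $\abs\Lambda\ll\delta^{-6}S\ell$ such that, for any $R'\ge(dS)^{10}R$, the function $f'=f\circ\beta_{\Gamma\cup\Lambda,R'}$ satisfies
\[F_{f'}\big(s_0+S\log(12\ell/\delta)\big)\ge F_f(s_0)-\delta.\]
\end{proposition}

\begin{proof}
Let $\epsilon=c_1\delta$ and $\eta=c_2\epsilon^2$, where $c_1,c_2>0$ are sufficiently small in terms of $q$. The constant $C$ is chosen last. We write $F=F_f$.

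\medskip\noindent\emph{Step 1: choosing a stable measure.}
Let $\theta=F(s_0)-\delta/2$. Choose $s\ge0$ to maximise $(F(s)-\theta)e^{-s/S}$, and let $\sigma=F(s)-\theta\in(0,2\ell]$. Comparison with $s_0$ gives
\[s\le s_0+S\log(4\ell/\delta)\ll S/\delta.\]
After scaling $f$ we may assume that $F(s)=0$. Let $\lambda=S/\max(\sigma,1)\in[S/2\ell,S]$. By maximality $F(s+x)\le\sigma(e^{x/S}-1)$ for all $x\ge-s$. Hence for $0\le x\le S$ we have
\begin{align}
F(s+x)&\le2x/\lambda,\label{eq-up}\\
F(s-x)&\le-x/2\lambda\quad\text{if }\sigma\ge1\text{ and }x\le s.\label{eq-down}
\end{align}

Let $\nu_0$ attain $F(s)$ and let $k_0=\lfloor\eta\lambda/\ell\rfloor$, so that $\eta k_0\ge\eta^2S/4\ell^2\gg C/\delta$. Under $\nu_0^{\otimes q}$ the mean of $g^{k_0}$ is at least $1$. The measure proportional to $g^{k_0}\nu_0^{\otimes q}$ therefore gives mass at most $e^{-\eta k_0}$ to $\{g<e^{-\eta}\}$. By \eqref{eq-sift} there is a measure $\nu$ with
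\begin{equation}\label{eq-nu}
\nu\le e^{s+\eta\lambda}\beta_1\quad\text{and}\quad\nu^{\otimes q}(g<e^{-\eta})\le e^{-\eta k_0}\le\eta.
\end{equation}
Let $P=f\circ\nu$. By \eqref{eq-up} and \eqref{eq-nu} we have $\norm P_q=1+O(\eta)$. We will show that $P$ is almost periodic. The points that we need to avoid are those in
\[W=\{w\in G:\langle\tau_wf,P^{q-1}\rangle<1-\epsilon\}.\]

\medskip\noindent\emph{Step 2: the effect of one sample.}
Let $E\subseteq W$ satisfy $\beta_1(E)=e^{\Delta-s}$ with $\Delta\ge-2\eta\lambda$, and let $x=\max(\lambda,\min(\Delta,S))$. We claim that if $y\sim\nu^{\otimes(q-1)}$ then, with probability at least $\epsilon/8$,
\begin{equation}\label{eq-shrink}
\beta_1\big(\{w\in E:g(w,y)\ge e^{-2\eta}\}\big)\le\exp(-\epsilon\eta x/32\ell)\,\beta_1(E).
\end{equation}

Let $\mu$ be $\beta_1$ conditioned on $E$, so that $\mu\le e^{s-\Delta}\beta_1$. Put
\[k=\lfloor\eta x/\ell\rfloor\ge\eta x/2\ell,\qquad u=(1+g)/2,\qquad Z(y)=\E_{w\sim\mu}u(w,y)^k.\]
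We will tilt $\mu\otimes\nu^{\otimes(q-1)}$ by $u^k$ while keeping the marginals of the $y_i$ fixed, as in Sinkhorn scaling. Among real functions $\phi$ on the support of $\nu$ with $\E_\nu\phi=0$, choose one that minimises
\[J(\phi)=\log\E_{y\sim\nu^{\otimes(q-1)}}Z(y)e^{\phi(y_1)+\cdots+\phi(y_{q-1})}.\]
A minimiser exists since $Z\ge2^{-k}$, so that $J(\phi)\to\infty$ as $\phi\to\infty$. Let $\pi$ be the measure proportional to
\[\mu(w)u(w,y)^k\prod_i\nu(y_i)e^{\phi(y_i)}.\]
By symmetry and the vanishing of the derivative of $J$, each $y_i$ has law $\nu$ under $\pi$. Jensen's inequality and the non-negativity of relative entropy now give
\begin{equation}\label{eq-gibbs}
\E_y\log Z(y)\le J(\phi)\le\E_\pi\Big(k\log u+\sum_i\phi(y_i)\Big)\le k\log\E_\pi u.
\end{equation}

We next show that $\E_\pi g\le1-\epsilon/2$. The marginal condition says that $e^{-\phi(y_1)}$ is proportional to a fixed weighted average of $u^k$ over the other variables. Changing $y_1$ changes $u$ by a factor of at most $e^\ell$, and so $\osc e^\phi\le k\ell$. Expand $u^k$ by the binomial theorem and apply \eqref{eq-sift} to each term. This writes $\pi$ as the average of a random product measure $\mu'\otimes\nu'^{\otimes(q-1)}$, where
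\[\mu'\le e^{\eta x}\mu,\qquad\nu'\le e^{2\eta x}\nu\le e^{s+3\eta x}\beta_1,\qquad\E\nu'=\nu.\]
With $Q=f\circ\mu'$ and $P'=f\circ\nu'$ we have $\E_\pi g=\E\langle Q,P'^{q-1}\rangle$ and $\E P'=P$. By \eqref{eq-up} we also have $\norm{P'}_q\le e^{6\eta x/\lambda}$.

Suppose first that $x>\lambda$. Then $\sigma>1$ and $x\le\Delta\le s$, so $\mu'\le e^{s-x/2}\beta_1$, and \eqref{eq-down} gives $\norm Q_q\le e^{-x/4\lambda}$. By H\"older's inequality
\[\E_\pi g\le\exp\big((6q\eta-\tfrac14)x/\lambda\big)\le e^{-1/8}\le1-\epsilon/2.\]

Suppose now that $x=\lambda$. Then $\mu'\le e^{s+3\eta\lambda}\beta_1$, and so $\norm Q_q\ll1$. Since $\E P'=P$, the first inequality in \eqref{eq-amgm} gives
\[\E\norm{P'^{q/2}-P^{q/2}}_2^2\le\E\norm{P'}_q^q-\norm P_q^q\ll\eta.\]
We use the bound $\abs{a^{q-1}-b^{q-1}}\le2\abs{a^{q/2}-b^{q/2}}(a+b)^{q/2-1}$ and H\"older's inequality to deduce that
\[\E\abs{\langle Q,P'^{q-1}-P^{q-1}\rangle}\le2\,\E\norm Q_q\norm{P'^{q/2}-P^{q/2}}_2\norm{P+P'}_q^{q/2-1}\ll\eta^{1/2}.\]
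As $\mu'$ is supported on $W$ we have $\langle Q,P^{q-1}\rangle<1-\epsilon$. Thus $\E_\pi g\le1-\epsilon/2$ in this case also, provided $c_2$ is small enough.

By \eqref{eq-gibbs} the random variable $-k^{-1}\log Z(y)$ has mean at least $\epsilon/4$. It is at most $\log2$, so it is at least $\epsilon/8$ with probability at least $\epsilon/8$. For such $y$, Markov's inequality gives
\[\mu(\{w:g(w,y)\ge e^{-2\eta}\})\le e^{2\eta k}Z(y)\le e^{-\epsilon k/16},\]
which proves \eqref{eq-shrink}.

\medskip\noindent\emph{Step 3: finding almost-periods.}
Take independent samples $y^{(1)},y^{(2)},\ldots$ from $\nu^{\otimes(q-1)}$ and let
\[E_j=\{w\in W:g(w,y^{(i)})\ge e^{-2\eta}\text{ for all }i\le j\}.\]
Let $\Delta_j=s+\log\beta_1(E_j)$. This sequence is non-increasing and $\Delta_0\le s$. While $\Delta_j\ge-2\eta\lambda$, the next sample has conditional probability at least $\epsilon/8$ of reducing it by at least $(\epsilon\eta/32\ell)\max(\lambda,\min(\Delta_j,S))$. The number of such reductions needed to pass below $-2\eta\lambda$ is
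\[\ll\frac\ell{\epsilon\eta}\Big(\frac sS+\log\frac S\lambda+1\Big)\ll\delta^{-4}\ell.\]
The expected number of samples needed is therefore $O(\delta^{-5}\ell)$. Hence there is some $1\le K\ll\delta^{-5}\ell$ such that, with probability at least $3/4$,
\begin{equation}\label{eq-good1}
\beta_1(E_K)\le e^{-s-2\eta\lambda}.
\end{equation}
If $C$ is large enough then $Ke^{-\eta k_0}\le\eta/4$. By \eqref{eq-nu} we then also have, with probability at least $3/4$,
\begin{equation}\label{eq-good2}
\nu\big(\{w:g(w,y^{(i)})\ge e^{-\eta}\text{ for all }i\le K\}\big)\ge1-\eta.
\end{equation}
Let $n=(q-1)K$, and let $\mathcal Y\subseteq G^n$ be the set of tuples of samples that satisfy both \eqref{eq-good1} and \eqref{eq-good2}. Then $\beta_1^{\otimes n}(\mathcal Y)\ge\frac12e^{-n(s+S)}$.

We now count diagonal translates, following Croot and Sisask \cite{CS}. Let $\rho=\eta/2nR$ and $B=\Bohr(\Gamma,\rho_0)$, with $\rho_0$ as in Lemma~\ref{lem-chang}. Translating every coordinate by some $t\in B$ changes $\beta_1^{\otimes n}$ by a factor of at most $2$. Averaging over $t$, we find $\mathbf y\in G^n$ such that
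\[T=\{t\in B:\mathbf y+t\in\mathcal Y\}\]
has relative density $\tau\ge\frac14e^{-n(s+S)}$ in $B$. Note that $\lo\tau\ll\delta^{-6}S\ell$.

Let $t,t'\in T$ and $v=t'-t$, so that $R\norm v_\Gamma\le\eta$. By the smoothness of $\beta_0$ we have $g(w+v,y+t')\ge e^{-\eta}g(w,y+t)$ for all $w$ and $y$. So if $w$ lies in the set in \eqref{eq-good2} for $\mathbf y+t$, and $w+v\in W$, then $w+v$ lies in the set $E_K$ for $\mathbf y+t'$. By \eqref{eq-nu}, \eqref{eq-good1}, and the smoothness of $\beta_1$,
\[\nu(W-v)\le\eta+e^{s+\eta\lambda}e^\eta e^{-s-2\eta\lambda}\le2\eta.\]
It follows that
\begin{equation}\label{eq-period}
\langle\tau_vP,P^{q-1}\rangle=\E_{w\sim\nu}\langle\tau_{w+v}f,P^{q-1}\rangle\ge1-2\epsilon\quad\text{for all }v\in T-T.
\end{equation}

\medskip\noindent\emph{Step 4: passing to a Bohr set.}
We use Parseval's identity on a square root, as Hosseini, Kelley, and Lovett \cite{HKL} do, so that no high convolution power of $T$ is needed. Let $\Phi=P^{q/2}\beta_0^{1/2}$. For any $v$ with $R\norm v_\Gamma\le\eta$, the smoothness of $\beta_0$ gives $\norm{\tau_vP}_q=1+O(\eta)$ and
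\[\norm{\tau_v\Phi-\Phi}_{\ell^2(G)}=\norm{\tau_vP^{q/2}-P^{q/2}}_2+O(\eta).\]
For such $v$, therefore, \eqref{eq-amgm} shows that each of the bounds
\begin{equation}\label{eq-equiv}
\langle\tau_vP,P^{q-1}\rangle\ge1-O(\epsilon)\quad\text{and}\quad\norm{\tau_v\Phi-\Phi}_{\ell^2(G)}^2\ll\epsilon
\end{equation}
implies the other, with constants independent of $c_1$.

Let $\omega(\gamma)=\abs G^{-1}\abs{\sum_x\Phi(x)\overline{\gamma(x)}}^2$, which has total mass $\norm P_q^q\ll1$. By Parseval's identity
\[\norm{\tau_v\Phi-\Phi}_{\ell^2(G)}^2=\sum_\gamma\omega(\gamma)\abs{1-\gamma(v)}^2.\]
Averaging over $v=t'-t$ with $t,t'\in T$, and using \eqref{eq-period}, we obtain
\[\sum_\gamma\omega(\gamma)\big(1-\abs{\E_{t\in T}\gamma(t)}^2\big)\ll\epsilon.\]
The characters with $\abs{\E_{t\in T}\gamma(t)}<1/2$ thus have $\omega$-mass $O(\epsilon)$. If $\Lambda$ and $\rho'$ are given by Lemma~\ref{lem-chang}, then $\abs\Lambda\ll\delta^{-6}S\ell$ and \eqref{eq-equiv} holds for every $v\in\Bohr(\Gamma\cup\Lambda,\rho')$.

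Our parameters satisfy $1/\rho'\ll d^2S^4R$ and $\abs{\Gamma\cup\Lambda}\ll dS^3$. By \eqref{eq-bohr}, the measure $\beta'=\beta_{\Gamma\cup\Lambda,R'}$ gives this Bohr set mass at least $1-\epsilon$. Hence $\langle P\circ\beta',P^{q-1}\rangle\ge1-O(\epsilon)$, and by H\"older's inequality
\[\norm{f'\circ\nu}_q=\norm{P\circ\beta'}_q\ge1-O(\epsilon)\ge e^{-\delta/2},\]
provided $c_1$ is small enough. Thus $F_{f'}(s+S)\ge F(s)-\delta/2\ge F(s_0)-\delta$. Since $s+S\le s_0+S\log(12\ell/\delta)$, the proof is complete.
\end{proof}

\subsection{Iterating the smoothing step}

We can now show that a function with no efficient density increment has small grid norms.

\begin{proposition}\label{prop-grid}
Let $\kappa\in(0,1/20]$, let $L$ be an integer that is sufficiently large in terms of $q$ and $\kappa$, and put
\[D=L^2(\log L)^{23}\quad\text{and}\quad R'=(dL)^{30}R.\]
Suppose that $f\ge0$ satisfies $f+\kappa\le\kappa e^L$ and
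\[\norm{f\circ\beta_{\Gamma\cup\Lambda,R'}}_\infty\le\exp(\kappa+\abs\Lambda/D)\quad\text{for all }\Lambda\subseteq\widehat G.\]
Then the function $K(y,z)=f(y+z)$, with $y\sim\beta_1$ and $z\sim\beta_0$, satisfies $\norm K_{U(q,L)}\le e^{4\kappa}$.
\end{proposition}

\begin{proof}
Let $\delta=(5(\log L)^2)^{-1}$, $S=C\delta^{-5}L^2$, and $\ell_i=\max(2^{-i}L,1/\kappa)$. Let $I\le2\log L$ be least such that $\ell_{I-1}=1/\kappa$. Put $s_i=L^2+2iS\log L$, so that $s_i\le S/\delta$ for $i\le I$. Starting from $f_0=f+\kappa$, we construct functions $f_0,\ldots,f_I$, each an average of translates of $f_0$, such that
\[\osc f_i\le\ell_i\quad\text{and}\quad F_{f_i}(s_i)\ge F_{f_0}(L^2)-i\delta.\]

Given $f_i$, Proposition~\ref{prop-step} provides $f_{i+1}=f_i\circ\beta_{\Gamma\cup\Lambda,R'}$ with the second property. Here $\abs\Lambda\ll\delta^{-6}S\ell_i$, which is at most $\kappa^2D\ell_i$ since $L$ is large. The function $f_{i+1}$ is an average of translates of $f_0\circ\beta_{\Gamma\cup\Lambda,R'}$, so our hypothesis gives
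\[\kappa\le f_{i+1}\le\exp(2\kappa+\kappa^2\ell_i).\]
Thus $\osc f_{i+1}\le\log(1/\kappa)+2\kappa+\kappa^2\ell_i\le\ell_i/2$, which is the first property.

At the last step we have $f_I\le e^{3\kappa}$, whence
\[F_{f_0}(L^2)\le3\kappa+I\delta\le4\kappa.\]
Now form $g$ from $f_0$, and take expectations under $\beta_1^{\otimes q}$. For $0\le k<L$, by \eqref{eq-sift}, the ratio $\E g^{k+1}/\E g^k$ is an average of values $\norm{f_0\circ\nu}_q^q$ with $\nu\le e^{kL}\beta_1$. It is therefore at most $e^{4\kappa q}$. Multiplying these ratios gives $\norm K_{U(q,L)}^{qL}\le\E g^L\le e^{4\kappa qL}$.
\end{proof}

\section{Counting solutions}\label{sec-count}

\subsection{Removing one layer}

The next lemma is a variant of the decoupling and unbalancing argument in \cite{FHHK} and \cite{Bek}, which goes back to \cite{KM} and \cite{KLM}.

\begin{lemma}\label{lem-star}
Let $m\ge1$, let $\xi=10^{-4}m^{-2}$, and let $p\ge2$ be even. Let $u_1,\ldots,u_r,z$ be independent random variables on finite sets, where $r\le m$. Let $K_j(u_j,z)\ge0$ satisfy $\norm{K_j}_{U(2m,p/\xi)}\le e^\xi$ for each $j$. Then
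\[\P_{u_1,\ldots,u_r}\Big(\E_zK_j(u_j,z)\ge e^{-\xi}\text{ for all }j\ \text{ and }\ \E_z\prod_jK_j(u_j,z)<\tfrac14\Big)\le me^{-p}.\]
\end{lemma}

\begin{proof}
Let $\chi_j(u)$ be the indicator of the event $\E_zK_j(u,z)\ge e^{-\xi}$. Let $H_j=K_j/\E_zK_j$ where $\chi_j=1$, and $H_j=0$ elsewhere. Then $\E_zH_j=\chi_j$ and $\norm{H_j}_{U(2m,p')}\le e^{2\xi}$, where $p'=p/\xi$. Define
\[J_j(u,u')=\E_z\big(H_j(u,z)-\chi_j(u)\big)\big(H_j(u',z)-\chi_j(u')\big),\]
so that $\E_zH_j(u,z)H_j(u',z)=\chi_j(u)\chi_j(u')+J_j(u,u')$. Every moment of $J_j$ is an average of squares, and $J_j$ vanishes unless $\chi_j(u)\chi_j(u')=1$. The binomial theorem therefore gives
\[\xi^{-p}\,\E J_j^p\le\binom{p'}p\E J_j^p\le\norm{H_j}_{U(2,p')}^{2p'}\le e^{4p}.\]
Let $D_j=\E_z(H_j-\chi_j)\prod_{i<j}H_i$. We expand $D_j^p$, average over each $u_i$ separately, and apply H\"older's inequality in $z_1,\ldots,z_p$. This gives
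\[\E D_j^p\le(\E J_j^p)^{1/2}\prod_{i<j}\norm{H_i}_{U(2m,p)}^p\le\big(e^2\xi^{1/2}e^{2\xi m}\big)^p\le(10m)^{-p}.\]
Outside an event of probability $me^{-p}$ we thus have $\abs{D_j}\le1/2m$ for all $j$. If in addition every $\chi_j(u_j)=1$ then $\E_z\prod_jH_j=1+\sum_jD_j\ge1/2$, and so $\E_z\prod_jK_j\ge e^{-\xi m}/2\ge1/4$.
\end{proof}

\subsection{Finite abelian groups}

\begin{proof}[Proof of Theorem~\ref{th-count}]
All constants may depend on $V$. We scale the vectors $v_i$ to lie in $\Z^m$. For each $j\in C_i$ choose $e_j\in V\cap\Z^m$ whose $j$th coordinate $e_{j,j}$ is non-zero and whose other coordinates in $C_i$ vanish. Let
\[M=\prod_i\prod_{j\in C_i}\abs{v_{i,j}e_{j,j}},\]
and let $w_1,\ldots,w_{\dim V}$ be a basis of $V\cap\Z^m$.

Let $\xi=10^{-4}m^{-2}$ and $\kappa=\xi^2/16$. Let $p\asymp\lo\alpha$ be an even integer exceeding a sufficiently large constant multiple of $\lo\alpha$. It suffices to prove the theorem with $L=p/\xi$. We put
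\[D=L^2(\log L)^{23}\quad\text{and}\quad R_0=L^{5t+200}.\]

\medskip\noindent\emph{The density increment.}
We carry out the whole iteration at once, by choosing a non-empty $\Gamma\subseteq\widehat G$, a real $R\ge1$, and $x_0\in G$ to maximise
\[1_A\circ\beta_{\Gamma,R}(x_0)\,\exp\Big(-\frac{\abs\Gamma}D-\kappa\frac{\log R}{\log R_0}\Big).\]
Let $d=\abs\Gamma$ and $\alpha_0=1_A\circ\beta_{\Gamma,R}(x_0)$. Comparison with the trivial character and $R=1$ gives
\[\alpha_0\ge\alpha,\qquad d\le DL+1\le L^4,\qquad\log R\ll L\log L.\]
By maximality, the function $f=1_A/\alpha_0$ satisfies
\begin{equation}\label{eq-spread}
\norm{f\circ\beta_{\Gamma',R'}}_\infty\le\exp\big(\kappa+(\abs{\Gamma'}-d)/D\big)
\end{equation}
for all non-empty $\Gamma'$ and all $1\le R'\le RR_0$.

\medskip\noindent\emph{A random solution.}
Let $R_i=L^{5i}R$ for $1\le i\le t+1$. Take independent random variables
\[a\sim\beta_{\Gamma,R},\qquad z_i,u_j\sim\beta_{\Gamma,R_i}\ \ (i\le t,\ j\in C_i),\qquad y_l\sim\beta_{\Gamma,R_{t+1}}\ \ (l\le\dim V).\]
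We say that those with law $\beta_{\Gamma,R_i}$ have \emph{level} $i$. Define $X\in V_G$ by
\[X=(x_0+a)\mathbf 1+\sum_{i\le t}M^i\Big(z_iv_i+\sum_{j\in C_i}u_je_j\Big)+M^{t+1}\sum_ly_lw_l.\]
Let $\mathcal S$ be the event that, for each $1\le i\le t+1$, every variable of level $i$ has $\norm\cdot_\Gamma\le6L^4/R_i$. By \eqref{eq-bohr} it fails with probability $O(e^{-p})$. We will show that
\begin{equation}\label{eq-goal}
\E\prod_{j\le m}f(X_j)\gg1.
\end{equation}

For $j\in C_i$ let $c_j=M^iv_{i,j}$ and $c_j'=M^ie_{j,j}$, both of which are coprime to $\abs G$. We can write
\[X_j=Y_j+c_jz_i+c_jT_j.\]
Here $Y_j$ is the sum of $x_0+a+c_j'u_j$ and the terms of level less than $i$, while $T_j$ is a combination of the variables of level greater than $i$ with bounded integer coefficients. Let
\[h_j(y)=\E_{z_i}f(y+c_jz_i)=f\circ\beta_{\Gamma/c_j,R_i}(y).\]
By \eqref{eq-spread} we have $h_j\le e^\kappa\le1+2\kappa$. Let $\mathcal G_i$ be the event that $h_j(Y_j)\ge1-\sqrt\kappa$ for all $j\in C_i$.

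The variable $Y_j+c_jz_i-x_0-a$ is independent of $a$, and on $\mathcal S$ it has $\norm\cdot_\Gamma\le\kappa/R$. Since $f\circ\beta_{\Gamma,R}(x_0)=1$, smoothness gives $\E h_j(Y_j)\ge1-2\kappa$. Applying Markov's inequality to $1+2\kappa-h_j(Y_j)$ for each $j$, we find that
\[\P(\mathcal G_1\cap\cdots\cap\mathcal G_t)\ge1-4m\sqrt\kappa\ge\tfrac12.\]

\medskip\noindent\emph{Removing the layers.}
Let $\Pi_i=\prod_{j\in C_i}f(X_j)$. We claim that
\begin{equation}\label{eq-layer}
\P\big(\mathcal G_i\text{ holds and }\E_{z_i}\Pi_i<\tfrac14\big)\ll e^{-p}.
\end{equation}
On $\mathcal G_i\cap\mathcal S$ we have $R_i\norm{T_j}_\Gamma\le\kappa$ for each $j\in C_i$, and so
\[\E_{z_i}f(X_j)=h_j(Y_j+c_jT_j)\ge e^{-\kappa}(1-\sqrt\kappa)\ge e^{-\xi}.\]
Now fix all variables except those of level $i$. For $j\in C_i$ we then have
\[f(X_j)=K_j(u_j,z_i),\quad\text{where }K_j(u,z)=f(b_j+c_j'u+c_jz)\]
for some fixed $b_j\in G$. The laws of $b_j+c_j'u_j$ and of $c_jz_i$ are both $(\Gamma/c_jc_j',\abs{c_jc_j'}R_i)$-smooth, and $(dL)^{30}\abs{c_jc_j'}R_i\le RR_0$. By \eqref{eq-spread} we may apply Proposition~\ref{prop-grid} with $q=2m$, which gives $\norm{K_j}_{U(2m,L)}\le e^{4\kappa}\le e^\xi$. Lemma~\ref{lem-star} now yields \eqref{eq-layer}.

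For $1\le i\le t+1$ let
\[Z_i=\E\,1_{\mathcal G_1\cap\cdots\cap\mathcal G_{i-1}}\Pi_i\cdots\Pi_t,\]
so that $Z_1$ is the left-hand side of \eqref{eq-goal} and $Z_{t+1}\ge1/2$. The events $\mathcal G_1,\ldots,\mathcal G_i$ do not depend on $z_i$. Nor do $\Pi_{i+1},\ldots,\Pi_t$, since $v_i$ vanishes on the later layers. Averaging over $z_i$ first, and using \eqref{eq-layer} and $f\le\alpha^{-1}$, we obtain
\[Z_i\ge\tfrac14Z_{i+1}-O(\alpha^{-m}e^{-p}).\]
By our choice of $p$ it follows that $Z_1\ge4^{-t-1}$, which is \eqref{eq-goal}.

We have shown that $\P(X\in A^m)\gg\alpha^m$. Conditioning on everything except the $y_l$, we see that $X$ takes each value with probability at most $(\max\beta_{\Gamma,R_{t+1}})^{\dim V}$. By \eqref{eq-bohr}, therefore,
\[\abs{V_G\cap A^m}\gg\alpha^m(8R_{t+1})^{-d\dim V}\abs{V_G}.\]
The first claim follows since $d\ll L^3(\log L)^{23}$ and $\log R_{t+1}\ll L\log L$. If $G$ is a vector space over a prime field $\mathbb F$ then $\norm\cdot_\Gamma$ vanishes on a subspace of codimension at most $d$. In this case $\max\beta_{\Gamma,R_{t+1}}\le\abs{\mathbb F}^d/\abs G$, which gives the second claim.
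\end{proof}

\subsection{The integers}

\begin{proof}[Proof of Theorems~\ref{th-main} and \ref{th-sys}]
As $k$-configurations form a layered system, it suffices to prove Theorem~\ref{th-sys}. We may assume that $N$ is large and that $A$ is non-empty.

Fix integer equations defining $V$. Embed $A$ in $G=\Z/N'\Z$, where $N'\asymp_VN$ is a prime so large that any solution modulo $N'$ with entries in $\{1,\ldots,N\}$ is a solution in $\Z$. Since no two coordinates agree throughout $V$, and $N'$ is large, at most $m^2\abs{V_G}/N'$ points of $V_G$ have two equal coordinates. By hypothesis these include all of $V_G\cap A^m$. Theorem~\ref{th-count} therefore gives
\[\log N\ll_VL^4(\log L)^{24},\quad\text{where }L=\log(3N'/\abs A).\]
Hence $L\gg_V(\log N)^{1/4}(\log\log N)^{-6}$, as required.
\end{proof}

\end{document}
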